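\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bZ}{\mathbb Z}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bC}{\mathbb C}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fz}{\mathfrak z}
\newcommand{\fso}{\mathfrak{so}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\tO}{\mathrm O}
\newcommand{\SO}{\mathrm{SO}}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\rank}{rank}

\begin{document}
\title[Modular varieties of even weight]
{Modular varieties of large period domains of even weight are not compactifiable}
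\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $D$ be a period domain for Hodge structures of even weight on a lattice $H$ of signature $(r,s)$, and let $\Gamma$ be the group of isometries of $H$ preserving $D$. Suppose that the discriminant group of $H$ has $\ell$ generators, that $\min(r,s)\ge3$, and that $\max(r,s)\ge\ell+18$. We show that $\Gamma\backslash D$ is not Zariski open in any compact complex space. This applies to the period space of surfaces of any degree at least five in $\mathbb P^3$. The proof rests on a restriction on the fundamental group at infinity of a compactifiable complex manifold.
\end{abstract}

\keywords{Hodge theory, period domain, compactification}
\subjclass[2020]{32G20, 32J05, 14D07, 11F06}
\maketitle

\section{Introduction}
\label{sec:introduction}

This paper contains two results on compactifications of complex spaces. The first is topological: it restricts the fundamental group at infinity of a complex manifold that can be compactified. The second is deduced from it: in even weight and large signature, the moduli space $\Gamma\backslash D$ of polarized Hodge structures cannot be compactified at all.

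A \emph{compactification} of a complex space $X$ is a compact complex space $\bar X$ containing $X$ as the complement of a closed analytic subset. Nothing else is required. In particular $\bar X$ need not be algebraic or K\"ahler, and no bundle or map defined on $X$ is assumed to extend.

Let $X$ be a connected complex manifold of dimension $n$, and let $\Omega\subset X$ be the complement of a compact set. We write $\partial[X]\in H_{2n-1}(\Omega;\bQ)$ for the boundary of the orientation class in $H_{2n}(X,\Omega;\bQ)$. For a group $\pi$, we write $B\pi$ for its classifying space, $\cd\pi$ for its cohomological dimension, and $Z_\pi(A)$ for the centralizer of a subgroup $A$.

\begin{theorem}
\label{thm:obstruction}
Let $\pi$ be a torsion-free group and $f:\Omega\to B\pi$ a continuous map. Suppose that
\begin{equation}
\label{eq:pairing}
\langle\, c\cup f^*x,\ \partial[X]\,\rangle\ \ne\ 0
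\end{equation}
for some $x\in H^k(\pi;\bQ)$ and some polynomial $c$ in the Chern classes of $X$. If $X$ has a compactification, then $\pi$ contains a finitely generated free abelian subgroup $A\ne1$ with
$$
\rank A+\cd Z_\pi(A)\ >\ k .
$$
\end{theorem}

The inequality cannot be improved. The cusp of a Hilbert modular surface has $k=3$, and the largest value of the left-hand side is $4$.

To state the application, let $(H,Q)$ be a non-degenerate integral symmetric lattice of signature $(r,s)$, and let $\ell$ be the least number of generators of its discriminant group $H^\vee/H$. Fix Hodge numbers of even weight, and let $D$ be a connected component of the space of Hodge structures on $H$ that have these Hodge numbers and are polarized by $Q$. Let $\tO^+(H)$ be the group of isometries of $H$ preserving $D$, and let $\widetilde\tO{}^+(H)$ be the subgroup acting trivially on $H^\vee/H$.

\begin{theorem}
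\label{thm:main}
Suppose that $\min(r,s)\ge3$ and $\max(r,s)\ge\ell+18$. Let $\Gamma$ be any group with $\widetilde\tO{}^+(H)\subset\Gamma\subset\tO^+(H)$. Then the normal complex space $\Gamma\backslash D$ has no compactification.
\end{theorem}

The condition $\min(r,s)\ge3$ says that the symmetric space of $\SO(r,s)$ is neither Hermitian nor real hyperbolic. For each $\ell$ the second condition omits only finitely many signatures, and in each of those the conclusion still holds for $\tO^+(H)$ with a suitable lattice $H$ (Remark \ref{rm:small}).

The primitive cohomology lattice of a smooth projective surface has $\ell\le1$, so the theorem applies to the period domain of every surface with $h^{2,0}\ge2$ and $h^{1,1}\ge20$. Among these are the surfaces of degree at least five in $\mathbb P^3$. Their monodromy group is $\widetilde\tO{}^+(H)$ by a theorem of Beauville \cite{Beauville}, so the target of their period map has no compactification. In degree four the target is quasi-projective.

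The question has its origin in the theorem of Baily and Borel \cite{BB}, which gives a projective compactification of $\Gamma\backslash D$ when $D$ is Hermitian symmetric. Griffiths \cite[\S9]{Griffiths} raised the problem of adding points at infinity to the modular variety $\Gamma\backslash D$ in general. The constructions that followed give partial compactifications, as topological spaces (Cattani \cite{Cattani}) or as logarithmic manifolds with slits (Kato and Usui \cite{KU}), and Watanabe \cite{Watanabe} found a counterexample to the conjecture of Kato and Usui on complete fans. Images of period maps behave much better: they are quasi-projective \cite{BBT} and have natural projective completions \cite{BFMT,LS}. Theorem \ref{thm:main} shows that no construction, Hodge-theoretic or not, can complete the ambient space as a complex space.

The closest earlier result is due to Griffiths, Robles and Toledo \cite{GRT}, following work of Carlson and Toledo \cite{CT} on compact quotients. They proved that for non-classical $D$ the space $\Gamma\backslash D$ is not algebraic, and recorded Koll\'ar's remark that it has no compactification bimeromorphic to a K\"ahler manifold. Their proof uses the Shafarevich map, which depends on compactness of cycle spaces and is not available on an arbitrary compact complex space. We remove the K\"ahler hypothesis, but for a smaller class of quotients. We do not treat odd weight, the case $\min(r,s)\le2$, or torsion-free groups of $\bQ$-rank at least three.

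The idea of the proof is as follows. The link of a normal crossing divisor carries local torus actions, an instance of the $F$-structures of Cheeger and Gromov \cite{CG}, and the Chern classes come from the space of orbits. Tori that do not inject into $\pi$ can be collapsed and contribute nothing to \eqref{eq:pairing}. Arguments of this kind for a global group action go back to Browder and Hsiang \cite{BH}. The remaining tori contribute only through their centralizers, which gives Theorem \ref{thm:obstruction}. For a period domain, \eqref{eq:pairing} comes from the positivity of $c_1$ on the compact subvarieties of $D$. For certain quadratic forms in seven and eight variables the centralizers are too small, and we find the corresponding quotients as fixed loci of finite groups in a finite cover of $\Gamma\backslash D$.

\section{Period Domains}
\label{sec:perioddomains}

\subsection{Notation}
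\label{S:notation}

Let the weight be $2m$. We choose the sign of $Q$ so that
$$
(-1)^{p-m+1}Q(v,\bar v)>0\qquad\text{for }0\ne v\in H^{p,q}.
$$
Thus $r$ is the sum of the $h^{p,q}$ with $p-m$ odd, and $s$ is the sum of those with $p-m$ even. In particular $r$ is even. From now on we assume that $r\ge4$ and $s\ge3$.

The group $\tO(H_\bR)$ acts transitively, with compact stabilizers, on the polarized Hodge structures with the given Hodge numbers, and $D$ is an orbit of its identity component $G$. A Hodge structure determines an oriented maximal positive subspace of $H_\bR$. Hence an isometry of determinant one that preserves $D$ lies in $G$.

We use $Q$ to identify $\fso(H_\bC)$ with $\Lambda^2H_\bC$. If $\{e_i\}$ is a basis of $H_\bC$ with $e_i\in H^{p_i,q_i}$, then the holomorphic tangent space of $D$ at this Hodge structure has basis
\begin{equation}
\label{eq:tangent}
\{\,e_i\wedge e_j\ :\ i<j,\ \ p_i+p_j<2m\,\}.
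\end{equation}

The next lemma is \cite[Lemma 5.1]{GRT} when $g\in G$. We also need it for isometries outside $G$, so we give a proof.

\begin{lemma}
\label{lem:codimension}
If $g\in\tO(H_\bR)$ and $g\ne\pm1$, then the fixed locus of $g$ in $D$ has codimension at least two.
\end{lemma}

\begin{proof}
Suppose that the fixed locus has codimension at most one at some point. Choose the $e_i$ at this point to be eigenvectors of $g$, with eigenvalues $\lambda_i$. Form a graph whose vertices are the $i$ with $p_i\le m$, two vertices being joined unless both have $p_i=m$. By \eqref{eq:tangent}, $\lambda_i\lambda_j=1$ on every edge with at most one exception. Remove the exceptional edge, if there is one.

Let $u$ be the number of vertices with $p_i<m$. Since $r\ge4$ and $s\ge3$, either $u\ge3$ and the original graph contains a complete graph on four vertices, or $u=2$ and it consists of $s$ triangles with a common edge. In both cases the remaining graph is connected. If it contains a triangle, then the eigenvalues at its vertices are all $1$ or all $-1$. Otherwise $u=2$ and the common edge was removed. Then $g$ is a scalar on $H^{m,m}$, this scalar is $\pm1$, and we reach the same conclusion. Since $g$ is real, $g=\pm1$.
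\end{proof}

\subsection{Compact subvarieties}
\label{S:compact}

Let $K\subset G$ be the maximal compact subgroup containing the stabilizer of a point of $D$. The fibers of $D\to G/K$ are connected compact complex submanifolds. The domain $D$ is open in its compact dual, a rational homogeneous variety, whose anticanonical bundle is ample. Therefore \emph{$c_1(D)$ restricts to an ample class on each fiber}.

\subsection{The boundary in Witt index two}
\label{S:boundary}

\begin{definition}
\label{def:special}
A rational quadratic space $V$ is \emph{special} if it has signature $(4,3)$ or $(4,4)$ and its Witt index over $\bQ$ is two.
\end{definition}

The equation $3(x^2+y^2)=z^2+w^2$ has no non-zero rational solution, as one sees by reducing modulo $3$. Hence for $\epsilon=\pm1$ the diagonal form
\begin{equation}
\label{eq:model}
V_\epsilon\ =\ \epsilon\,\langle\,2,\,6,\,2,\,6,\,-2,\,-2,\,-2,\,-2\,\rangle
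\end{equation}
is special. So is every subspace of $V_\epsilon$ of signature $(4,3)$, because indefinite rational forms in at least five variables are isotropic.

Let $V$ be special, of dimension $\nu\in\{7,8\}$. Let $G=\SO(V_\bR)^0$, and let $\Lambda\subset G$ be a torsion-free arithmetic subgroup. By Borel and Serre \cite{BS}, $Y=\Lambda\backslash G/K$ is the interior of a compact manifold. Its boundary $B$ is a closed orientable manifold of dimension
$$
k\ =\ 4(\nu-4)-1\ =\ 11\ \text{ or }\ 15 .
$$
The $\Lambda$-covering of $B$ is homotopy equivalent to the rational Tits building $\cT$ of $\SO(V)$, compatibly with the action of $\Lambda$ \cite[\S8]{BS}. Since the Witt index is two, $\cT$ is a connected graph, namely a building of type $B_2$. So $B$ is connected and aspherical, and $\pi=\pi_1(B)$ is a torsion-free extension
\begin{equation}
\label{eq:extension}
1\longrightarrow\Phi\longrightarrow\pi\longrightarrow\Lambda\longrightarrow1
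\end{equation}
in which $\Phi=\pi_1(\cT)$ is free.

\begin{lemma}
\label{lem:centralizers}
Every finitely generated abelian subgroup $A\ne1$ of $\pi$ satisfies $\rank A+\cd Z_\pi(A)\le k$.
\end{lemma}

The proof occupies the next section.

\section{Proof of Lemma \ref{lem:centralizers}}
\label{sec:proofcentralizers}

Put $a=\rank A$ and $Z=Z_\pi(A)$, and let $\bar A$ and $\bar Z$ be the images of these groups in $\Lambda$. By \eqref{eq:extension},
\begin{equation}
\label{eq:plusone}
\cd Z\ \le\ 1+\cd\bar Z .
\end{equation}
A torsion-free discrete subgroup of a real algebraic group acts freely on the quotient by a maximal compact subgroup, which is contractible. Its cohomological dimension is therefore at most the dimension of that quotient. We use this several times.

Suppose first that $A$ contains an element $\varphi\ne1$ of $\Phi$. Then $\bar Z$ preserves the free homotopy class of $\varphi$ in $\cT$, and hence the unique closed edge path without backtracking in that class. A subgroup of finite index in $\bar Z$ fixes every edge of this path. In a building of type $B_2$, the first and fifth edges of a path without backtracking are opposite chambers. So this subgroup lies in the intersection of two opposite minimal parabolic $\bQ$-subgroups. The intersection is $\mathbb G_m^2\times\SO(V_0)$, where $V_0$ has signature $(2,\nu-6)$. The $\mathbb G_m$-components of an element of $\Lambda$ are rational units, hence $\pm1$, and the symmetric space of $\SO(V_0)$ has dimension at most $4$. Thus $\cd\bar Z\le4$, and $a\le\cd Z\le5$. This proves the lemma in this case.

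We may now assume that $A\cong\bar A$. If $a=1$, note that $\bar Z$ has infinite index in $\Lambda$, since $\Lambda$ is Zariski dense in $\SO(V)$ and $\bar A$ is not central. So $Z$ is the fundamental group of a non-compact aspherical $k$-manifold, and $\cd Z\le k-1$, as required.

Finally suppose that $a\ge2$. Let $\fa\subset\fg=\fso(V)$ be the Lie algebra of the Zariski closure of $\bar A$, and let $\fz(\fa)$ be its centralizer in $\fg$. Then $a\le\dim\fa$ and $\cd\bar Z\le\dim\fz(\fa)$. By \eqref{eq:plusone} it is enough to show that
\begin{equation}
\label{eq:lie}
\dim\fa+\dim\fz(\fa)\ \le\ k-1
\end{equation}
for every abelian algebraic $\bQ$-subalgebra $\fa\subset\fg$ with $\dim\fa\ge2$. The right-hand side is $10$ for $\nu=7$ and $14$ for $\nu=8$.

\begin{proof}[Proof of \eqref{eq:lie}]
For a complex semisimple Lie algebra $\fl$, let $\alpha$ be the largest dimension of an abelian subalgebra, and let $\beta$ be the largest dimension of the centralizer of a non-zero element. The values of $\alpha$ were found by Malcev \cite{Malcev}, and $\beta$ is the codimension of the smallest non-zero adjoint orbit \cite{CM}. We need the following values:
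$$
\begin{array}{c|ccc|cc|cc}
\fl&\fso_5&\fsl_3&\fsl_2^2&\fsl_4&\fsl_2^3&\fso_7&\fso_8\\ \hline
\alpha&3&2&2&4&3&5&6\\
\beta&6&4&4&9&7&&
\end{array}
$$
An abelian subalgebra of dimension $\alpha$ is its own centralizer. Hence every non-zero abelian $\fa'\subset\fl$ satisfies
\begin{equation}
\label{eq:crude}
\dim\fa'+\dim\fz_\fl(\fa')\ \le\ \max(2\alpha,\ \alpha-1+\beta).
\end{equation}
The table also shows that $\dim\fa\le\nu-2$.

\medskip

\noindent\emph{Case 1: $\fa$ contains a non-zero semisimple element.}
Then $\fz(\fa)_\bC$ lies in a maximal proper Levi subalgebra $\bC\oplus\fl$. Here $\fl$ is $\fso_5$, $\fsl_3$ or $\fsl_2^2$ if $\nu=7$, and $\fsl_4$ or $\fsl_2^3$ if $\nu=8$. The projection $\fa'$ of $\fa_\bC$ to $\fl$ is non-zero, because $\dim\fa\ge2$. The left-hand side of \eqref{eq:lie} exceeds that of \eqref{eq:crude} by at most $2$. The latter is at most $8$ if $\nu=7$ and at most $12$ if $\nu=8$, so \eqref{eq:lie} holds.

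The same list shows that an abelian subalgebra of $\fg_\bC$ containing a non-zero semisimple element has dimension at most $\nu-3$.

\medskip

In the remaining cases $\fa$ consists of nilpotent elements, since it is algebraic. A nilpotent $y\in\fg$ with Jordan blocks of sizes $\lambda_i$ belongs to a rational $\fsl_2$-triple. The positive weight spaces of the triple span a rational totally isotropic subspace of dimension $\sum\lfloor\lambda_i/2\rfloor$. As the Witt index is two, a non-zero $y$ has one of the types
$$
(2,2,1,\dots),\qquad(3,1,\dots),\qquad(3,3,1,\dots),\qquad(5,1,\dots),
$$
where the dots stand for further $1$'s. We take the dimensions and reductive parts of their centralizers from \cite[\S6.1]{CM}.

\medskip

\noindent\emph{Case 2: $\fa$ contains an element $y$ of type $(3,3,1,\dots)$ or $(5,1,\dots)$.}
Then $\dim\fz(y)$ is at most $7$ if $\nu=7$ and at most $10$ if $\nu=8$. This gives \eqref{eq:lie} when $\dim\fa\le\nu-4$. If $\dim\fa=\nu-3$, then $\fz(\fa)_\bC$ contains no non-zero semisimple element, by the last observation in Case 1. But $\fz(y)_\bC$ does contain one, because $y$ has two blocks of the same size. So $\dim\fz(\fa)<\dim\fz(y)$, and \eqref{eq:lie} holds again. If $\dim\fa=\nu-2$, then $\fz(\fa)=\fa$, and the left-hand side of \eqref{eq:lie} is $10$ or $12$ respectively.

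\medskip

\noindent\emph{Case 3: $\fa$ contains an element $y$ of type $(3,1,\dots)$.}
Write $y=e\wedge v$, where $e$ is isotropic and $v\in e^\perp$ is not. Let $V'$ be the orthogonal complement of a non-degenerate three-dimensional subspace containing $e$ and $v$. It has dimension $j=\nu-3$ and Witt index at most one. Identifying $V'$ with $e\wedge V'$, we have
$$
\fz(y)\ =\ \bQ y\ \oplus\ \bigl(V'\rtimes\fso(V')\bigr).
$$
Accordingly $\fa=\bQ y\oplus\fa'$ and $\fz(\fa)=\bQ y\oplus\fz'$, with $\fa'\ne0$. We must show that $\dim\fa'+\dim\fz'$ is at most $8$ for $j=4$ and at most $12$ for $j=5$.

If $\fa'\subset V'$ has dimension $i$, then $\fz'=V'\rtimes\Lambda^2(\fa'^\perp)$. The sum is $i+j+\binom{j-i}2$, which satisfies the bound for $1\le i\le j$. Otherwise some element of $\fa'$ has non-zero image $y'$ in $\fso(V')$. This image is nilpotent, and the bound on the Witt index forces it to have type $(3,1,\dots)$. Then
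$$
\dim\fz'\ \le\ \dim\ker y'+\dim\fz_{\fso(V')}(y'),
$$
which is $2+2$ for $j=4$ and $3+4$ for $j=5$. Since $\dim\fa'\le j$, the bound follows.

\medskip

\noindent\emph{Case 4: every non-zero element of $\fa$ has type $(2,2,1,\dots)$.}
Such an element is a decomposable bivector whose plane is totally isotropic. Take independent $y_1,y_2\in\fa$. Since $y_1+y_2$ is decomposable, we can write $y_i=e\wedge e_i$ with $e,e_1,e_2$ independent. The vectors $e_1$, $e_2$ and $e_1+e_2$ are isotropic and orthogonal to the isotropic vector $e$. So $e,e_1,e_2$ span a totally isotropic subspace of dimension three, and this case does not occur.
\end{proof}

This completes the proof of Lemma \ref{lem:centralizers}.

\section{Proof of Theorem \ref{thm:obstruction}}
\label{sec:proofobstruction}

Suppose that $X$ has a compactification $\bar X$, and that
\begin{equation}
\label{eq:small}
\rank A+\cd Z_\pi(A)\ \le\ k
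\end{equation}
for every finitely generated abelian subgroup $A\ne1$ of $\pi$. We show that the pairing \eqref{eq:pairing} vanishes. We may assume that $X$ is not compact. In this section cohomology means \v Cech cohomology with rational coefficients.

\subsection{The link at infinity}

By resolution of singularities we may assume that $\bar X$ is a connected manifold and that $E=\bar X\setminus X=\bigcup_{i\in J}E_i$ is a divisor with simple normal crossings. After blowing up its strata in order of increasing dimension, we may also assume that each intersection $E_I=\bigcap_{i\in I}E_i$ is empty or connected. We only consider the non-empty sets $I\subset J$ with $E_I\ne\emptyset$.

Let $\tau:\hat X\to\bar X$ be the real oriented blow-up along $E$ (see \cite{KN}). Explicitly, choose Hermitian metrics on the line bundles $\mathcal O(E_i)$, and let $s_i$ be their defining sections. A point of $\hat X$ is a point $z\in\bar X$ together with unit vectors $\theta_i\in\mathcal O(E_i)|_z$ such that $s_i(z)=|s_i(z)|\,\theta_i$. The space $\hat X$ is a compact topological manifold with interior $X$ and boundary $L=\tau^{-1}(E)$.

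Each $L_I=\tau^{-1}(E_I)$ is a compact connected manifold with corners, of dimension $2n-|I|$. The torus $T_I=\bR^I/\bZ^I$ acts freely on it by rotating the $\theta_i$ with $i\in I$. These actions are compatible with the inclusions $L_{I'}\subset L_I$ and $T_I\subset T_{I'}$ for $I\subset I'$.

Pushing $L$ a short way into a collar gives a map $\iota:L\to\Omega$ with $\iota_*[L]=\partial[X]$. As a map to $\bar X$, it is homotopic to $\tau$. Since the Chern classes of $X$ extend to $\bar X$, we have $\iota^*c=\tau^*c_E$ for a class $c_E\in H^{2n-1-k}(E)$. Writing $x_L=\iota^*f^*x$, we must prove that
\begin{equation}
\label{eq:goal}
\tau^*c_E\cup x_L\ =\ 0\quad\text{in }H^{2n-1}(L).
\end{equation}

Let $\tilde L\to L$ be the principal $\pi$-bundle classified by $f\circ\iota$, and let $\tilde L_I$ be the inverse image of $L_I$. An orbit of $T_I$ gives homomorphisms
\begin{equation}
\label{eq:orbit}
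\bZ^I\longrightarrow\pi_1(L_I)\longrightarrow\pi .
\end{equation}
The image of the first is central, as it is for the orbit of any action of a connected group. The kernel $N_I$ of the composite does not depend on the orbit. It is a primitive sublattice because $\pi$ is torsion-free, so it is the fundamental group of a subtorus $T_I^0\subset T_I$. For $I\subset I'$ we have $T^0_I\subset T^0_{I'}$.

\begin{definition}
The set $I$ is \emph{independent} if $N_I=0$, and \emph{dependent} otherwise.
\end{definition}

\subsection{Collapsing the dependent tori}

We first thicken $L$, so that collapsing the tori $T_I^0$ lowers the dimension of an open set. Let $\Delta_J$ be the simplex with vertex set $J$, with barycentric coordinates $t=(t_i)$ and faces $\Delta_I$. Put
$$
L^\sharp\ =\ \bigcup_I\,L_I\times\Delta_I\ \subset\ L\times\Delta_J .
$$
The fibers of the projection $p:L^\sharp\to L$ are simplices. So $p^*$ is an isomorphism, by the Vietoris--Begle theorem.

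Fix $0<\delta<1/|J|$. For $t\in\Delta_J$ define the non-empty sets
$$
I(t)=\{i:t_i\ge\delta\},\qquad I^\circ(t)=\{i:t_i>\delta\}.
$$
Let $q:L^\sharp\to P$ be the quotient by the equivalence relation
$$
(z,t)\sim(gz,t),\qquad g\in T^0_{I(t)} .
$$
Since the tori $T_I^0$ increase with $I$, the graph of this relation is the union over $I$ of the compact sets given by $g\in T_I^0$ and $t_i\ge\delta$ for all $i\in I$. Hence $P$ is compact and metrizable.

The map $\tau\circ p:L^\sharp\to E$ factors through $P$. Let $c_P$ be the pull-back of $c_E$ to $P$. The bundle $p^*\tilde L$ also descends to $P$. Indeed, by the definition of $T_I^0$ it has a section over each fiber of $q$. This section extends to a neighborhood of the fiber, which may be taken saturated because $q$ is closed. Two such sections differ by a locally constant function, which descends to $P$ because the fibers of $q$ are connected. We obtain a principal $\pi$-bundle $\tilde P\to P$. Let $x_P\in H^k(P)$ be the pull-back of $x$ by its classifying map. Then
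$$
q^*(c_P\cup x_P)\ =\ p^*(\tau^*c_E\cup x_L),
$$
so \eqref{eq:goal} will follow if $c_P\cup x_P=0$.

Let $P_0\subset P$ be the set of points for which $I^\circ(t)$ is independent. It is closed, because $I^\circ(t)$ can only grow under a small change of $t$. The vanishing of $c_P\cup x_P$ is a consequence of the next two lemmas.

\begin{lemma}
\label{lem:dimension}
The restriction $H^{2n-1}(P)\to H^{2n-1}(P_0)$ is injective.
\end{lemma}

\begin{proof}
Let $L_S^\circ$ be the part of $L_S$ that lies over no $E_i$ with $i\notin S$. It is a manifold of dimension $2n-|S|$. At a point of $P\setminus P_0$ the set $I(t)$ is dependent. So $P\setminus P_0$ is covered by the images of the continuous injections
$$
(L_S^\circ/T_I^0)\times\{t\in\Delta_S:I(t)=I\}\longrightarrow P
$$
with $I\subset S$ dependent. Each source is $\sigma$-compact. Since $T^0_I$ has positive dimension and acts freely, each has dimension at most
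$$
(2n-|S|-1)+(|S|-1)\ =\ 2n-2 .
$$
By the countable sum theorem of dimension theory, $P\setminus P_0$ has covering dimension at most $2n-2$. Therefore $H^{2n-1}(P,P_0)=H_c^{2n-1}(P\setminus P_0)=0$.
\end{proof}

\begin{lemma}
\label{lem:vanishing}
The class $x_P$ restricts to zero on $P_0$.
\end{lemma}

\begin{proof}
Let $\cK$ be the complex with one simplex $\Delta_I\times\{C\}$ for each independent $I$ and each connected component $C$ of $\tilde L_I$. The face of this simplex corresponding to $I'\subset I$ is labeled by the component of $\tilde L_{I'}$ that contains $C$. The group $\pi$ acts on $\cK$, with one orbit of simplices for each independent $I$. The stabilizer $\pi_I$ of a simplex fixes it pointwise, and is conjugate to the image of $\pi_1(L_I)$ in $\pi$. By \eqref{eq:orbit} it centralizes a free abelian group of rank $|I|$. So \eqref{eq:small} gives
$$
\cd\pi_I\ \le\ k-|I| .
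$$
In the spectral sequence
$$
E_1^{i,j}=\bigoplus_{\substack{I\text{ independent}\\ |I|=i+1}}H^j(\pi_I)
\ \Longrightarrow\ H^{i+j}(\cK\times_\pi E\pi)
$$
all terms with $i+j\ge k$ therefore vanish. Thus $H^k(\cK\times_\pi E\pi)=0$.

It remains to factor the classifying map of $\tilde P_0\to P_0$ through $\cK\times_\pi E\pi$. For this it suffices to find an equivariant map $\tilde P_0\to\cK$. Represent a point of $\tilde P_0$ by $(\tilde z,t)$ with $\tilde z\in\tilde L$. Let $I=I^\circ(t)$, and let $C$ be the component of $\tilde L_I$ containing $\tilde z$. Send $(\tilde z,t)$ to the point of $\Delta_I\times\{C\}$ whose barycentric coordinates are proportional to the numbers $t_i-\delta$, $i\in I$.

This does not depend on the representative, since the possible $\tilde z$ form a connected subset of $\tilde L_I$. To check continuity, let $(\tilde z',t')$ be close to $(\tilde z,t)$, with $I'=I^\circ(t')$ independent. Then $I\subset I'\subset I(t)$, so $\tilde z$ and $\tilde z'$ both lie in $\tilde L_{I'}$. They lie in the same component, because $\tilde L_{I'}$ is locally connected. Hence the two images lie in a common simplex, one of finitely many, and have close barycentric coordinates. The map is clearly equivariant.
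\end{proof}

This proves \eqref{eq:goal}, and with it Theorem \ref{thm:obstruction}.

\section{Proof of Theorem \ref{thm:main}}
\label{sec:proofmain}

We first apply Theorem \ref{thm:obstruction} to special quadratic spaces, and then reduce the general case to this one by means of a finite subgroup of $\pm\Gamma$.

\subsection{Special quadratic spaces}

\begin{proposition}
\label{prop:special}
Let $V$ be special, let $D_V$ be a connected period domain for $V$, and let $\Lambda\subset\SO(V_\bR)^0$ be a torsion-free arithmetic subgroup. Let $R$ be a rational homogeneous variety, possibly a point. Then $X=(\Lambda\backslash D_V)\times R$ has no compactification.
\end{proposition}

\begin{proof}
We use the notation of \S\ref{S:boundary}. The map $X\to Y$ is a fiber bundle whose fibers are connected compact complex submanifolds, say of dimension $d$. By \S\ref{S:compact}, and because $R$ has ample anticanonical bundle, $c_1(X)^d$ has non-zero integral over a fiber.

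Let $\Omega\subset X$ be the inverse image of an open collar $B\times(0,1)\subset Y$, and let $f:\Omega\to B=B\pi$ be the projection. The class $\partial[X]$ is represented by the inverse image of $B\times\{\frac12\}$. If $x$ generates $H^k(B;\bQ)$, integration over the fibers gives
$$
\langle\,c_1(X)^d\cup f^*x,\ \partial[X]\,\rangle\ \ne\ 0 .
$$
By Lemma \ref{lem:centralizers}, the conclusion of Theorem \ref{thm:obstruction} fails for $\pi$. So $X$ has no compactification.
\end{proof}

\subsection{A finite group of isometries}

We need two results of Nikulin \cite[Corollaries 1.10.2 and 1.13.3]{Nikulin}. Let $M$ be an even lattice of signature $(r,s)$ whose discriminant group can be generated by $l$ elements.
\begin{enumerate}
\item[(a)] If $t_\pm\ge0$, $t_++t_->l$ and $t_+-t_-\equiv r-s\pmod 8$, then there is an even lattice of signature $(t_+,t_-)$ with the same discriminant form as $M$.
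\item[(b)] If $M$ is indefinite and $r+s\ge l+2$, then every even lattice with the same signature and discriminant form is isometric to $M$.
\end{enumerate}
A \emph{root} is a vector of square $\pm2$. The reflection in a root preserves the lattice and acts trivially on the discriminant group.

\begin{lemma}
\label{lem:finitegroup}
Under the hypotheses of Theorem \ref{thm:main} there are an orthogonal decomposition
$$
H_\bQ\ =\ V\oplus W_0\oplus W_+\oplus W_-
$$
and a finite group $F\subset\pm\Gamma$ with the following properties. The space $V$ is special, and $W_0$, $W_+$, $W_-$ are definite. The non-zero summands are the isotypic components of the rational representation of $F$, and $V$ is the fixed subspace. Finally, $F$ fixes a point of $D$.
\end{lemma}

\begin{proof}
Let $M\subset H$ be the sublattice of vectors of even square. It has index at most two, so its discriminant group can be generated by $\ell+2$ elements. Put $\epsilon=1$ if $r\ge s$ and $\epsilon=-1$ otherwise. Choose $t$ with
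$$
\ell+2<t\le\ell+10,\qquad \epsilon t\equiv r-s\pmod 8 .
$$
By (a) there is an even definite lattice $N$, of sign $\epsilon$ and rank $t$, with the discriminant form of $M$. Since $\max(r,s)\ge t+8$, it follows from (b) that
$$
M\ \cong\ E_8(\epsilon)\oplus N\oplus M',
$$
where $M'$ is an orthogonal sum of hyperbolic planes and copies of $E_8(\pm1)$. Each of these summands of $M'$ is rationally spanned by mutually orthogonal roots, so $M'_\bQ$ has an orthogonal basis of roots. This basis has $s$ negative members if $\epsilon=1$, and $r$ positive members if $\epsilon=-1$.

The lattice $E_8$ contains four mutually orthogonal copies of the root lattice $A_2$, and $A_2\otimes\bQ\cong\langle2,6\rangle$. Let $W_0\subset E_8(\epsilon)_\bQ$ be the span of two of these copies, and let $V_1$ be the span of the other two. We define $V$ so that $\dim V\equiv s\pmod2$:
\begin{itemize}
\item If $s$ is even, $V$ is spanned by $V_1$ and four basis roots of $M'$ of sign $-\epsilon$.
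\item If $s$ is odd and $\epsilon=1$, $V$ is spanned by $V_1$ and three negative basis roots of $M'$.
\item If $s$ is odd and $\epsilon=-1$, $V$ is spanned by the orthogonal complement of a root in $V_1$ and four positive basis roots of $M'$.
\end{itemize}
In each case $V$ is isometric to the space $V_\epsilon$ of \eqref{eq:model} or to a subspace of it of signature $(4,3)$. So $V$ is special.

The orthogonal complement of $V\oplus W_0$ is the orthogonal sum of $N_\bQ$ and of lines spanned by roots. Let $W_+$ be the sum of the positive summands and $W_-$ the sum of the negative ones. Both have even dimension.

Let $g_0$ be a rotation of order three on each of the two copies of $A_2$ in $W_0$, and the identity on $W_0^\perp$. Let $g_\pm$ be $-1$ on $W_\pm$ and the identity on $W_\pm^\perp$. These three isometries generate a finite group $F$ with the stated isotypic components. Each is a product of reflections in roots and, possibly, of the isometry that is $-1$ on $N$ and $1$ on $N^\perp$. So every element of $F$ preserves $M$ and acts on $M^\vee/M$ as $\pm1$. Since $M\subset H\subset H^\vee\subset M^\vee$, it also preserves $H$ and acts on $H^\vee/H$ as $\pm1$.

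To find a fixed point, decompose $H_\bR$ into mutually orthogonal definite planes, together with one negative line if $s$ is odd. By the parities arranged above, we can do this so that each piece lies in the real span of $V$, of $W_+$, of $W_-$, or of one of the two copies of $A_2$ in $W_0$. Then $F$ acts on each plane by rotations. For each $p>m$ take $h^{p,q}$ of the planes of sign $(-1)^{p-m+1}$, and give the two isotropic lines in the complexification of each the types $(p,q)$ and $(q,p)$. Give what remains the type $(m,m)$. This is a polarized Hodge structure fixed by $F$. The group $\tO(V_\bR)$ commutes with $F$ and meets every component of $\tO(H_\bR)$, so we can move this fixed point into $D$. In particular $F$ preserves $D$, and therefore $F\subset\pm\widetilde\tO{}^+(H)\subset\pm\Gamma$.
\end{proof}

\subsection{Reduction to a fixed locus}
\label{S:reduction}

We use the extension theorem of Grauert and Remmert \cite[Exp.~XII, Th\'eor\`eme 5.4]{SGA}: a finite unramified covering of the complement of a nowhere dense closed analytic subset of a normal complex space extends uniquely to a finite normal branched covering. Its use together with Lemma \ref{lem:codimension} follows the treatment of algebraic structures in \cite[\S5.1]{GRT}.

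\begin{proof}[Proof of Theorem \ref{thm:main}]
Since $-1$ acts trivially on $D$, we may assume that $-1\in\Gamma$. Then $\Gamma$ contains the group $F$ of Lemma \ref{lem:finitegroup}. Suppose that $X=\Gamma\backslash D$ has a compactification $\bar X$. Passing to the normalization of the closure of $X$, we may take $\bar X$ to be normal and irreducible.

Let $\Gamma'\subset\Gamma$ be the normal subgroup of elements congruent to $1$ modulo $3$. It is neat: the eigenvalues of each element generate a torsion-free group. So $X'=\Gamma'\backslash D$ is a manifold, and $X'\to X$ is finite. Over the regular locus $X_{\mathrm{reg}}$ this is a map of manifolds, so its critical locus there is empty or a hypersurface. By Lemma \ref{lem:codimension} it is empty. The complement of $X_{\mathrm{reg}}$ in $\bar X$ is analytic, so the covering extends to a finite normal covering $\bar X'\to\bar X$. By uniqueness, $\bar X'$ is a compactification of $X'$, and the action of $F$ on $X'$ extends to it.

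The fixed locus of $F$ in $\bar X'$ is a compact analytic set. Its intersection with $X'$ is a closed submanifold, and the closure of a connected component of that submanifold is an irreducible component of the fixed locus. Hence
\begin{equation}
\label{eq:fixed}
\text{every connected component of $(X')^F$ has a compactification.}
\end{equation}

Let $D_F$ be a connected component of the non-empty set $D^F$. Since $D\to X'$ is an $F$-equivariant covering map, $D_F$ covers a component $X_F$ of $(X')^F$. We now identify $X_F$.

At each point of $D_F$, the isotypic components $V$, $W_0$, $W_\pm$ are Hodge substructures. The identity component of the centralizer of $F$ in $\tO(H_\bR)$ is $\SO(V_\bR)^0\times K'$, where $K'$ is compact because $W_0$ and $W_\pm$ are definite. The tangent space of $D^F$ at any point is the image of $\fso(H_\bR)^F$, so this group is transitive on $D_F$. Thus
$$
D_F\ =\ D_V\times R,
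$$
where $D_V$ is a connected period domain for $V$, and $R$ is a complex orbit of $K'$ in a variety of flags in $V^\perp_\bC$. Such an orbit is a closed orbit of the complexification of $K'$, so $R$ is a rational homogeneous variety.

Suppose that $\gamma\in\Gamma'$ takes a point $\phi\in D_F$ into $D_F$. For $g\in F$, the commutator $\gamma^{-1}g^{-1}\gamma g$ lies in $\Gamma'$ and fixes $\phi$, so it is trivial. Hence $\gamma$ centralizes $F$ and preserves $D_F$. It acts with finite order on the definite spaces $W_0$ and $W_\pm$, and so acts trivially on them, by neatness. Neatness also gives $\det\gamma=1$, so $\gamma\in\SO(V_\bR)^0$ by \S\ref{S:notation}. Conversely, every element of the torsion-free arithmetic group $\Lambda=\Gamma'\cap\SO(V_\bR)^0$ preserves $D_F$. Therefore
$$
X_F\ \cong\ (\Lambda\backslash D_V)\times R ,
$$
and \eqref{eq:fixed} contradicts Proposition \ref{prop:special}.
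\end{proof}

\begin{remark}
\label{rm:small}
The hypothesis on $\max(r,s)$ was used only to construct $F$. Given any Hodge numbers of even weight with $\min(r,s)\ge3$, choose a special space $V$ with $\dim V\equiv s\pmod2$. Let $H$ be the orthogonal sum of an integral lattice in $V$, a positive definite lattice and a negative definite lattice, with total signature $(r,s)$. Take $W_0=0$, and let $W_\pm$ be the spans of the two definite summands. The group generated by $g_+$ and $g_-$ then satisfies the conclusion of Lemma \ref{lem:finitegroup} for $\Gamma=\tO^+(H)$. By the proof above, $\tO^+(H)\backslash D$ has no compactification.
\end{remark}

\end{document}
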